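\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\F}{\mathbf F}\newcommand{\Q}{\mathbf Q}\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}\newcommand{\bS}{\mathbf S}\newcommand{\bL}{\mathbf L}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
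\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\pr}{pr}

\title{Chow groups of triple products of elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Beilinson--Bloch conjecture predicts that the Chow group of the triple product motive $h^1(E_1)\otimes h^1(E_2)\otimes h^1(E_3)$ is torsion when its central $L$-value is nonzero. We prove the conjecture for this motive, for non-isotrivial elliptic curves over a global function field of odd characteristic, whenever the trilinear period of the associated cusp forms is nonzero. There is no restriction on ramification. It follows that the Griffiths group of $E_1\times E_2\times E_3$ is torsion. The proof decomposes the diagonal using a flop of the moduli space of shtukas with two legs. The flop is related to the elliptic curves by theta cycles pulled back from a Deligne--Lusztig variety.
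\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An $L$-value can be used to bound algebraic cycles in two steps. One first bounds a Selmer group, and one then shows that the Abel--Jacobi map embeds the cycles into it. For divisors the second step is the Mordell--Weil theorem. In higher codimension there is no substitute for that theorem, and Chow groups over global fields are rarely known even to have finite rank. In this paper we bound a Chow group of codimension two cycles directly, by constructing the required rational equivalences.

\subsection{Arithmetic background}
Let $Y$ be a smooth projective variety over a global field. Beilinson \cite{Be} and Bloch \cite{Bl} conjectured that the group of homologically trivial cycles in $\CH^i(Y)$ has rank equal to the order of vanishing of $L(H^{2i-1}(Y),s)$ at $s=i$. The same prediction is made for direct summands of the motive of $Y$.

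A basic test case beyond divisors is that of curves on a product of three curves. It contains the cycles of Gross--Kudla and Gross--Schoen \cite{GK,GS}, and for products of elliptic curves it was studied by Buhler--Schoen--Top \cite{BST}. Over number fields there are strong results on the associated Selmer groups, for example those of Liu \cite{Liu}. They do not control the kernel of the Abel--Jacobi map. Over function fields the bound on Selmer groups follows from the cohomological formula for the $L$-function, so in analytic rank zero this kernel is the whole problem.

\subsection{Main result}
Let $X$ be a smooth, projective, geometrically connected curve over $k=\F_q$, with $q$ odd. Let $F$ be its function field and $\A$ the ring of adeles. Let $E_1,E_2,E_3$ be non-isotrivial elliptic curves over $F$, not necessarily distinct, and put
\[
Y=E_1\times_FE_2\times_FE_3,\qquad \mathsf M=h^1(E_1)\otimes h^1(E_2)\otimes h^1(E_3).
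\]
Concretely, $\CH^2(\mathsf M)$ is the subspace of $\CH^2(Y)\otimes\Q$ on which the inversion of each $E_i$ acts by $-1$. The center of $L(\mathsf M,s)$ is $s=2$.

Each $E_i$ has an associated cuspidal automorphic representation $\pi_{E_i}$ of $\PGL_2(\A)$. The \emph{trilinear period} is
\[
\cP(f_1,f_2,f_3)=\int_{\PGL_2(F)\backslash\PGL_2(\A)}f_1(g)f_2(g)f_3(g)\,dg,\qquad f_i\in\pi_{E_i}.
\]
It is a finite sum, because cusp forms have compact support.

\begin{thm}\label{thm: main}
Suppose that $\cP$ is not identically zero. Then $\CH^2(\mathsf M)=0$ and $L(\mathsf M,2)\neq0$. In particular, the Beilinson--Bloch conjecture holds for $\mathsf M$.
\end{thm}

\begin{cor}\label{cor: griffiths}
Under the same hypothesis, every homologically trivial $1$-cycle on $Y$ has a nonzero multiple which is algebraically trivial.
\end{cor}

\begin{remark}
One expects that $\cP\ne0$ exactly when $L(\mathsf M,2)\neq0$ and all local root numbers of $\mathsf M$ are $+1$. Over number fields this is a theorem of Harris--Kudla \cite{HK}, combined with Prasad's local criterion \cite{Pr}. We do not know a reference over function fields, and we do not prove it in general. We also do not treat periods on division algebras, or positive analytic rank.
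\end{remark}

For the smallest semistable conductors the period can be computed by hand. This gives a criterion in terms of the $L$-value, and explicit examples. Write $a_v(E)$ for the usual trace of Frobenius, which is $\pm1$ at a place of multiplicative reduction.

\begin{thm}\label{thm: four}
Let $F=\F_q(t)$. Suppose that the $E_i$ all have conductor equal to the same set $\Sigma$ of four rational points, and that $a_s(E_1)a_s(E_2)a_s(E_3)=-1$ for each $s\in\Sigma$. If $L(\mathsf M,2)\neq0$, then $\CH^2(\mathsf M)=0$.

All these hypotheses hold if $q\equiv1\pmod{10}$ and each $E_i$ is the constant quadratic twist of
\[
y^2+(1-t)xy-ty=x^3-tx^2.
\]
\end{thm}

\subsection{Discussion}
Over function fields, earlier cases of the conjecture in higher codimension were isotrivial; see \cite{Br1} and the work of Jannsen and Kahn discussed there. Broe \cite{Br2} then obtained non-isotrivial cases, such as the generic fibers of Lefschetz pencils on cubic fourfolds. These results use known cases of the Tate conjecture, together with control of the Chow groups of the total space over $k$. Neither input is available for the fourfold over $k$ underlying a general $Y$, and we use neither.

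The relation between periods and partial Frobenius that we exploit has a cohomological predecessor: the Kolyvagin systems of Yun--Zhang \cite{YZ} and the Clifford relations of Liu--Wang and Wang \cite{LW,Wa}. Theorem \ref{thm: flop} is a relation of this kind with two legs. It holds modulo rational equivalence, at arbitrary level, and on the elliptic curves themselves.

To pass from shtukas to elliptic curves we need algebraic correspondences of the type conjectured by Logan--Weinstein \cite{LoW}, who constructed them for tame curves with conductor of degree four. Our argument also requires the correspondences to be eigenvectors of partial Frobenius in the Chow group.

\subsection{Commentary on the proof}
\subsubsection{The flop}
A shtuka of rank two has a pole and a zero. Its two modifications can be performed in either order, and the two resulting moduli spaces differ by a flop. The flopping curves $C_g$ are indexed by the points $g$ of an adelic quotient. A divisor $\theta$ therefore defines an automorphic function $f_\theta(g)=\theta\cdot C_g$. Under a flop, the product of three divisors changes by $\sum_gf_{\theta_1}(g)f_{\theta_2}(g)f_{\theta_3}(g)$, which is a trilinear period.

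We apply this to divisors with coefficients in $h^1(E_i)\boxtimes h^1(E_i)$. Partial Frobenius gives a second comparison between the two sides of the flop. The two comparisons express the period times the diagonal of $\mathsf M$ through $\Frob-q^2$. As in Soul\'e's argument \cite{So}, the latter operator kills cycles of codimension two.

\subsubsection{Theta cycles}
The tensor product of a shtuka and two Drinfeld modules is a symplectic bundle of rank eight. Its global sections define a map to a Deligne--Lusztig variety. On that variety, the Maslov index provides an orthogonal bundle of rank four. Our cycles are made from its square root Euler class \cite{EG,OT}. They are cycle-theoretic counterparts of Lysenko's theta sheaf \cite{Ly} and of Kontsevich's multiplication kernel \cite{Ko}, though no sheaf theory enters their construction. A sign ambiguity is removed by comparing two transverse Lagrangian subbundles, a technique used by Feng--Yun--Zhang \cite{FYZ} and Feng--Khan \cite{FK} for the modularity of higher theta series.

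\subsection{Outline}
In \S\ref{sec: divisors} we study divisors with elliptic coefficients on moduli of shtukas, and in \S\ref{sec: flop} we prove the flop formula. In \S\ref{sec: DL} we construct cycles on a Deligne--Lusztig variety, and in \S\ref{sec: theta} we pull them back to shtukas. The results above are proved in \S\ref{sec: vanishing}.

\section{Notation and conventions}

\subsection{Spaces}
Unlabelled products are over $k$, and $\Frob$ is the $q$-power Frobenius. For a sheaf on $X\times T$, or a subspace of a $k$-vector space extended to $T$, a superscript $\sigma$ denotes pullback by $\Frob_T$. A \emph{rational} vector or subspace is one defined over $k$.

Let $\eta^2=\Spec(F\otimes_kF)$. This is an excellent Dedekind scheme. We write $x,y\colon\eta^2\to X$ for the projections, $\Delta\in\eta^2$ for the diagonal point, and $\bar\eta$ for a geometric generic point of $\eta^2$. Morphisms lying over $\Frob\times\mathrm{id}$ are denoted by $\Phi$.

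\subsection{Chow groups}\label{ssec: chow}
Fix a prime $\ell\nmid q$. From now on, Chow groups, \'etale cohomology and automorphic forms have coefficients in $\Lambda=\ol\Q_\ell$. This is harmless, since $\pi_E$ is defined over $\Q$.

For a product in which some factors are elliptic curves, $\CH^*(-)^-$ denotes the summand on which the inversion of each of those factors acts by $-1$. Over a field,
\[
\CH^0(E\times E')^-=0,\qquad \CH^1(E\times E')^-=\Hom(E,E')\otimes\Lambda.
\]
The projection to $\CH^*(-)^-$ kills cycles supported on the $n$-torsion of an elliptic factor. Indeed, $[n]_*$ acts on this summand by $n$, and it moves such cycles to the zero section.

\section{Divisors with elliptic coefficients}\label{sec: divisors}

Fix a non-isotrivial elliptic curve $E/F$. In this section we introduce a group of codimension two cycles that behaves like a divisor class group. On moduli of shtukas, we show that its elements extend canonically to compactifications and give rise to cusp forms.

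\subsection{Definition}
Let $T$ be a regular scheme or Deligne--Mumford stack, flat and of finite type over $\eta^2$. Write $E_x,E_y$ for the two pullbacks of $E$, and set
\[
D_E(T)=\CH^2\bigl(T\times_{\eta^2}(E\times E)\bigr)^-.
\]
Since $E$ is non-isotrivial, $\Hom(E_x,E_y)=0$ over any field lying over the generic point of $\eta^2$.

\begin{lemma}\label{lem: localization}
For a dense open $T^\circ\subset T$ there is an exact sequence
\[
\bigoplus_D\Hom_{k(D)}(E_x,E_y)\otimes\Lambda\to D_E(T)\to D_E(T^\circ)\to0,
\]
where $D$ runs over the components of closed fibers of $T\to\eta^2$ that do not meet $T^\circ$.
\end{lemma}

\begin{proof}
Apply the localization sequence and \S\ref{ssec: chow}. Points of $T$ of codimension at least two contribute nothing, and neither do horizontal divisors.
\end{proof}

We write $[D]\otimes h$ for the image of a homomorphism $h$. If $\gamma$ is a complete curve in a geometric fiber $T_b$, then pulling back and integrating over $\gamma$ defines a \emph{degree}
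\[
\theta\cdot\gamma\in\Hom_b(E_x,E_y)\otimes\Lambda.
\]
Put $\bL=H^1(E_x)\otimes H^1(E_y)(1)$. This local system is absolutely irreducible by Igusa's theorem. Each $\theta$ has a class in $H^2(T,\bL(1))$, which computes its degrees.

\subsection{Moduli of shtukas}\label{ssec: shtukas}
Let $N\subset X$ be a finite subscheme. Let $\Xi$ be the group generated by an idele of nonzero degree. Let $S$ and $S'$ be the quotients by $\Xi$ of the stacks over $\eta^2$ classifying chains of rank two bundles on $X$, with level $N$ structure,
\[
\cF_0\subset\cF_1\supset\cF_2=\cF_0^\sigma\qquad\text{and}\qquad\cF_0\supset\cF_1'\subset\cF_2=\cF_0^\sigma
\]
respectively. Each upper modification has length one at $x$, and each lower modification has length one at $y$. Passing to a \emph{deeper level} means enlarging $N$ and shrinking $\Xi$. Any two levels have a common refinement, and $\GL_2(\A)$ acts on the tower. We use the following facts.

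\begin{enumerate}
\item[(S1)] Both stacks are Deligne--Mumford and smooth of relative dimension two. Their generic fibers have finitely many components. Every quasi-compact open substack becomes a separated scheme at a deeper level \cite{Dr3,Dr4,LL}.
\item[(S2)] Rotating the chain defines the partial Frobenius $\Phi\colon S\to S'$, a finite radicial surjection of degree $q^2$. It commutes with $\GL_2(\A)$ \cite{Dr3,LL}.
\item[(S3)] The two stacks are canonically isomorphic away from the locus $\cF_0=\cF_2$. In $S$ this locus is a union of curves $C_g\cong\PP^1_F$ over $\Delta$, indexed by the groupoid $\Bun_{2,N}(k)/\Xi$. The same holds in $S'$. The blow-ups of these curves in $S$ and $S'$ agree. The exceptional divisors $e_g\cong\PP^1\times\PP^1$ have normal bundle $\cO(-1,-1)$, and the two blow-downs contract opposite rulings.
\item[(S4)] The sheaves $\cH^j$ of fiberwise compactly supported cohomology of $S$, formed as a colimit over quasi-compact opens, are ind-lisse on $(X-N)^2$. They agree with those of $S'$ \cite{Xue,VL}.
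\item[(S5)] For a place $v\notin N$ of degree $d$, the Hecke operator $T_v$ and the central operator $S_v$ extend to endomorphisms of $\cH^j$. On $v\times(X-N)$, the operator $\Phi_v=(\Phi^*)^d$ satisfies $\Phi_v^2-T_v\Phi_v+q^dS_v=0$. This is \cite[Proposition 7.1]{VL} with the half Tate twists removed.
\end{enumerate}

Statement (S3) is checked on the local model \cite{Va}. Near $\cF_0=\cF_2$ one has $\cF_2=(1+m/(\varpi-x))\cF_0$, where $\varpi$ is a coordinate on $X$ and $m$ is a $2\times2$ matrix with $\det m=0$ and $\Tr m=x-y$. The stacks $S$ and $S'$ correspond to the two small resolutions of the cone $\det m=0$.

By (S1) and (S4), the sheaf $\cH^4$ is lisse of finite rank. Hence some quasi-compact open $S^\circ\subset S$ is dense in every fiber. By Lemma \ref{lem: localization}, the group $D_E(S^\circ)$ is the same for all such $S^\circ$, and we call it $D_E(S)$. By (S3) we have $D_E(S)=D_E(S')$. Thus pullback by $\Phi\times\Frob_E\times\mathrm{id}$ defines an endomorphism $\Phi^*$ of $D_E(S)$.

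\subsection{Extension to compactifications}
Let $S^\circ$ be a quasi-compact, fiberwise dense open subscheme. A \emph{model} of $S^\circ$ is a regular scheme $\cS$, proper over $\eta^2$, containing $S^\circ$ as a dense open. Since $\dim S^\circ=3$, models exist and any compactification is dominated by one \cite{CP}.

Every connected component of a geometric fiber $\cS_b$ has exactly one irreducible component meeting $S^\circ$. To see this, pass to the strict henselization at $b$. As $\cH^4$ is lisse, each connected component of $\cS$ then has geometrically irreducible generic fiber, and contributes a line to $\cH^4_b$.

We call a class in $D_E(\cS)$ \emph{trivial at infinity} if it has degree zero on every complete curve in a geometric fiber of $\cS-S^\circ$.

\begin{prop}\label{prop: extension}
Let $\theta\in D_E(S)$. There is a quasi-compact open $S^\theta\subset S$ with the following property. At any deeper level, let $S^\circ$ be a quasi-compact open subscheme containing the preimage of $S^\theta$, and let $\cS$ be a model of $S^\circ$. Then $\theta$ has a unique extension $\bar\theta\in D_E(\cS)$ that is trivial at infinity. The same holds for $S'$.
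\end{prop}

\begin{proof}
\emph{Uniqueness.} Work over the strict henselization at a closed point $b$. Let $w=\sum[D]\otimes h_D$, with $h_D\in\bL_b$ and with all $D$ disjoint from $S^\circ$. Suppose that $w$ has degree zero on all curves in its support. Applying $\Q$-linear functionals to $\bL_b$ reduces us to rational coefficients. By Zariski's lemma, applied on a hyperplane section of a projective modification, $w$ is a combination of connected components of the full fiber. Each of these meets $S^\circ$, so $w=0$. Uniqueness now follows from Lemma \ref{lem: localization}.

\emph{A class with compact support.} Choose a fiberwise dense quasi-compact open subscheme $S^0$, deepening the level if necessary, and a model of it. On the generic fiber, $\theta$ extends uniquely. This extension has degree zero on every curve, because $\Hom_{\bar\eta}(E_x,E_y)=0$. Its cohomology class therefore lifts to
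\begin{equation}\label{eq: alpha}
\alpha\in H^2_c(S^0_{\bar\eta})\otimes\bL_{\bar\eta}(1).
\end{equation}
The lift is unique up to $H^1$ of the boundary curve, which has weights $\le1$. Comparing on a common dominating model shows that $\alpha$ also maps to the class of $\theta$ on the generic fiber of any model of any larger open, at any deeper level.

By (S4) we can choose $S^\theta\supset S^0$, a lisse sheaf $\cG$ on $\eta^2$, and a map from $\cG$ to the fiberwise $H^2_c$ of $S^\theta$, such that $\alpha$ comes from $\cG_{\bar\eta}\otimes\bL_{\bar\eta}(1)$. Then for every specialization of $\bar\eta$ to a geometric closed point $b$, the class $\alpha$ comes from some $\alpha_b\in H^2_c(S^\circ_b)\otimes\bL_b(1)$.

\emph{Existence.} Take any extension $\theta^\dagger\in D_E(\cS)$. The difference between its class and $\alpha_b$ lies in
\[
\ker\bigl(H^2(\cS_b)\to H^2(\cS_{\bar\eta})\bigr)\otimes\bL_b(1).
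\]
This kernel is spanned by the classes of the components of $\cS_b$. Indeed, by purity and the Hochschild--Serre sequence, its quotient by their span embeds into $H^1(\cS_{\bar\eta})_I(-1)$, where $I$ is the inertia group. That space has weights $\geq3$, whereas $H^2(\cS_b)$ has weights $\le2$ \cite{De}.

So the difference is the class of some $w_b=\sum[D]\otimes h_D$ with $h_D\in\bL_b$. Subtracting connected components of the full fiber, we may assume that all the $D$ are disjoint from $S^\circ$. Since $\alpha_b$ has compact support, $w_b$ and $\theta^\dagger$ have the same degree on all curves in $\cS_b-S^\circ_b$. By the first paragraph this characterizes $w_b$, which is therefore Galois invariant. By Zarhin's isogeny theorem \cite{Za}, it comes from the first term of Lemma \ref{lem: localization}. Only finitely many fibers have a component outside $S^\circ$, so we may put $\bar\theta=\theta^\dagger-\sum_bw_b$.
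\end{proof}

\subsection{The associated automorphic form}
Since $\operatorname{End}(E)=\mathbf Z$, each $\theta\in D_E(S)$ defines a $\Lambda$-valued function on $\GL_2(F)\backslash\GL_2(\A)$ by
\[
f_\theta(g)=\theta\cdot C_g.
\]
This construction is $\GL_2(\A)$-equivariant as the level varies.

\begin{prop}\label{prop: cuspidal}
If $\Phi^*\theta=q\theta$, then $f_\theta\in\pi_E$.
\end{prop}

\begin{proof}
In the preceding proof, enlarge $S^\circ$ to contain a given $C_g$. We find that $f_\theta(g)$ is the degree of $\alpha_\Delta$ on $C_g$. Hence $f_\theta$ has finite support modulo $\Xi$.

Let $\ol\cH$ be the quotient of $\cH^2$ by its part of weights $\le1$. Restriction to $C_g$ factors through $\ol\cH$. The image $\bar\alpha$ of \eqref{eq: alpha} in $\ol\cH\otimes\bL(1)$ is independent of all choices. It is therefore Galois invariant and satisfies $\Phi^*\bar\alpha=q\bar\alpha$. By (S4) we may view it as a map of sheaves $\bL^\vee(-1)\to\ol\cH$ on $U\times U$, for some dense open $U\subset X$.

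Let $v\in U$ have degree $d$, and let $\varphi_v$ be the geometric Frobenius on $H^1(E_v)$. On $v\times U$ we have $\Phi_v\bar\alpha=\bar\alpha u$, where $u$ is the transpose of $q^d\varphi_v^{-1}\otimes1$. Since $u^2-a_v(E)u+q^d=0$, relation (S5) gives
\[
(T_v-a_v(E))\,\bar\alpha\,u=q^d(S_v-1)\,\bar\alpha.
\]
Both $(T_v-a_v(E))\bar\alpha$ and $(S_v-1)\bar\alpha$ are maps of sheaves out of an absolutely irreducible local system. So both vanish if $u$ is not scalar, and this is the case whenever $E_v$ is ordinary.

Thus $T_vf_\theta=a_v(E)f_\theta$ and $S_vf_\theta=f_\theta$ for almost all $v$. A compactly supported Hecke eigenfunction is cuspidal \cite[\S8]{VL}. We conclude by strong multiplicity one.
\end{proof}

\section{The flop formula}\label{sec: flop}

We now multiply three classes and compare the results on the two sides of the flop.

\subsection{Decomposition of the diagonal}
Regard $Y\times Y$ as a scheme over $\eta^2$, with the endomorphism $\Phi=\Frob_Y\times\mathrm{id}$. Let $\Delta_Y^-\in\CH^4(Y\times Y)^-$ be the projection of the diagonal.

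\begin{thm}\label{thm: flop}
For $i=1,2,3$, let $\theta_i\in D_{E_i}(S)$ satisfy $\Phi^*\theta_i=q\theta_i$. Then there are $K,K'\in\CH^4(Y\times Y)^-$ and a constant $c\neq0$ such that
\[
\Phi_*K=q^2K',\qquad K-K'=c\,\cP(f_{\theta_1},f_{\theta_2},f_{\theta_3})\,\Delta_Y^-.
\]
\end{thm}

\begin{proof}
Choose opens $S^\circ\subset S$ and $S'^\circ\subset S'$ by imposing the same bound on the instability of $\cF_0$. Take the bound so large that Proposition \ref{prop: extension} applies, for all three classes, to $S^\circ$, $S'^\circ$ and $\Phi^{-1}(S'^\circ)$. Then pass to a level at which $S^\circ\cup\Phi^{-1}(S'^\circ)$ and $S'^\circ$ are schemes.

For a model $\cS$ of $S^\circ$, let $K$ be the pushforward to $Y\times Y$ of
\[
\bar\theta_1\bar\theta_2\bar\theta_3\in\CH^6\bigl(\cS\times_{\eta^2}(Y\times Y)\bigr).
\]
Define $K'$ in the same way from the extensions $\bar\theta_i'$ to a model $\cS'$ of $S'^\circ$. Triviality at infinity is preserved by pullback to a dominating model, and by enlarging the open subset. By uniqueness, $K$ and $K'$ are therefore independent of the models and of the sufficiently large opens.

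\emph{First identity.} Choose a model of $\Phi^{-1}(S'^\circ)$ on which $\Phi$ extends to a morphism to $\cS'$. The boundary maps to the boundary, so uniqueness gives $\Phi^*\bar\theta_i'=q\bar\theta_i$. After taking the product with $Y\times Y$, the map $\Phi$ has degree $q^2\cdot q^3$. By the projection formula, $q^3\Phi_*K=q^5K'$.

\emph{Second identity.} Start with a model $\cS$ of $S^\circ$, and obtain $\cS'$ by flopping the curves $C_g\subset S^\circ$. This does not change the boundary, so $\bar\theta_i$ and $\bar\theta_i'$ agree away from the flopping curves. Write $f_i=f_{\theta_i}$. On the common blow-up, Lemma \ref{lem: localization} gives
\[
\bar\theta_i'=\bar\theta_i+\sum_g[e_g]\otimes f_i(g).
\]
The coefficient is found by intersecting with the ruling of $e_g$ contracted in $\cS'$. On the two rulings of $e_g$, the class $\bar\theta_i$ has degrees $(f_i(g),0)$, and $\bar\theta_i'$ has degrees $(0,-f_i(g))$. Now expand
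\[
\bar\theta_1'\bar\theta_2'\bar\theta_3'-\bar\theta_1\bar\theta_2\bar\theta_3
=(\bar\theta_1'-\bar\theta_1)\bar\theta_2'\bar\theta_3'+\bar\theta_1(\bar\theta_2'-\bar\theta_2)\bar\theta_3'+\bar\theta_1\bar\theta_2(\bar\theta_3'-\bar\theta_3).
\]
By the projective bundle formula and \S\ref{ssec: chow}, a product of two classes of degrees $(a,a')$ and $(b,b')$ integrates over $e_g$ to $ab'+a'b$. This holds modulo rational equivalence. The first and third terms thus contribute zero, and the second contributes $-\sum_gf_1(g)f_2(g)f_3(g)\,\Delta_Y^-$. The sum includes the entire support of the $f_i$, so it is a nonzero constant times the period.
\end{proof}

\section{Cycles on a Deligne--Lusztig variety}\label{sec: DL}

It remains to construct classes $\theta$ with $f_\theta\neq0$. This section contains the linear algebra. We fix a symplectic vector space $\bS$ over $k$.

\subsection{The Maslov index}\label{ssec: maslov}
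Let $L_1,\dots,L_m$ be Lagrangians in $\bS\otimes K$, for a field $K\supset k$. By \cite{Th}, the middle cohomology of
\[
\bigoplus_{i\in\mathbf Z/m}L_i\cap L_{i+1}\to\bigoplus_iL_i\to\bS\otimes K
\]
carries the nondegenerate quadratic form $\sum_{i<j}\langle l_i,l_j\rangle$. Its class in the Witt group $W(K)$ is the Maslov index $\tau(L_1,\dots,L_m)$. We recall its properties.
\begin{itemize}
\item The triple index is an alternating cocycle, and $\tau(L_1,L_2,L_3,L_4)=\tau(L_1,L_2,L_3)+\tau(L_1,L_3,L_4)$.
\item Up to sign, $\tau(L_1,L_2,L_3)$ is the class of the possibly degenerate form $l_2+l_3\mapsto\langle l_2,l_3\rangle$ on $L_1\cap(L_2+L_3)$. In particular it vanishes if this space equals $L_1\cap L_2+L_1\cap L_3$.
\end{itemize}
Applying $\sigma$ to all the $L_i$ does not change $\tau$, since $a^q\equiv a$ modulo squares.

\subsection{The orientation cover}\label{ssec: orientation}
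Let $\cD$ be the variety of pairs of Lagrangians $(B_0,B_1)$ such that, with $B_2=B_0^\sigma$, both $B_0\cap B_1$ and $B_1\cap B_2$ have codimension two in $B_1$. It is smooth, since the graph of Frobenius is transverse to the corresponding space of triples. The rotation $\rho(B_0,B_1)=(B_1,B_2)$ satisfies $\rho^2=\Frob$.

For a $K$-point of $\cD$ and a rational Lagrangian $A$, put
\begin{equation}\label{eq: witt}
w=\tau(A,B_0,B_1,B_2)=\tau(A,B_0,B_1)+\tau(A,B_1,B_2)\in W(K).
\end{equation}
Replacing $A$ by $A'$ changes $w$ by $\pm(\tau(A,A',B_0)-\tau(A,A',B_0^\sigma))=0$. The second expression shows that $w$ is invariant under $\rho$.

The charts $\cD_A=\{B_0\cap A=0\}$ cover $\cD$, since any Lagrangian is transverse to some coordinate Lagrangian. On $\cD_A$, the quadratic spaces of $(A,B_0,B_1,B_2)$ form an orthogonal bundle of rank four,
\[
\cT=\{(b_0,b_1,b_2)\in B_0\oplus B_1\oplus B_2:\ b_0+b_1+b_2\in A\}\big/\bigl((B_0\cap B_1)\oplus(B_1\cap B_2)\bigr).
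\]
Let $\wt\cD$ be the normalization of $\cD$ in the discriminant algebra of $w$ at the generic points. Over $\cD_A$, it classifies a choice of one of the two families of isotropic planes in $\cT$, which we call \emph{positive}. Hence $\wt\cD\to\cD$ is an \'etale double cover. It has the following properties.

\begin{enumerate}
\item[(O1)] It splits over any field-valued point at which $w=0$.
\item[(O2)] The rotation lifts to $\wt\rho\colon\wt\cD\to\wt\cD$. The map $\wt\rho^{\,2}$ differs from $\Frob$ by a deck transformation, so $(\wt\rho^{\,*})^4=q^4$ on $\CH^2(\wt\cD)$.
\item[(O3)] Let $\cD^\flat$ be the open subset where $B_0\cap B_2$ has codimension four in $B_0$. Forgetting $B_1$ makes $\cD^\flat$ a Grassmann bundle over a variety $\cD_4$. Indeed, $B_1$ is equivalent to the plane $(B_0\cap B_1)/(B_0\cap B_2)$. Since Grassmannians are simply connected, $\wt\cD|_{\cD^\flat}$ is pulled back from a double cover $\wt\cD_4$. Its Chow ring is generated over $\CH^*(\wt\cD_4)$ by the Chern classes of $B_0/(B_0\cap B_1)$.
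\end{enumerate}

\subsection{The cycles}\label{ssec: cycles}
Fix a rational Lagrangian $A$ and a rational vector $v$. On $\cD_A$ there is a unique $b\in B_0\cap(v+A)$. Put $\zeta=\langle v,b\rangle$. Then $\langle b,b^\sigma\rangle=\zeta^q-\zeta$, so the section $\mathsf s=(b,0,-b^\sigma)$ of $\cT$ is isotropic along $\{\zeta=0\}$.

Restrict to the open subset $b\neq b^\sigma$, where $\mathsf s$ does not vanish, and pass to the double cover. Along $\{\zeta=0\}$ there is a unique positive isotropic plane containing $\mathsf s$. Let $\cM$ be its quotient by $\mathsf s$. The quotient of the negative plane by $\mathsf s$ is then $\cM^{-1}$. Let
\[
z_{A,v}\in\CH^2(\wt\cD)
\]
be any extension of $c_1(\cM)\cap\operatorname{div}(\zeta)$. We take it to be zero on components that miss the chart or on which $\zeta$ is identically zero.

\subsection{A test family}\label{ssec: test}
Suppose that $\bS=\bS_1\oplus\bS_1^\vee$ with $\dim\bS_1=n$, and fix $2\le r\le n-2$. Let $G$ be the variety of $r$-dimensional subspaces $R\subset\bS_1$ with $\dim R/(R\cap R^\sigma)=1$. It is smooth of pure dimension $n-1$. For nonzero rational $s\in\bS_1$ and $s'\in\bS_1^\vee$, there are reduced divisors
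\[
Z(s)=\{s\in R\},\qquad Z(s')=\{s'\in R^\perp\}.
\]

\begin{lemma}\label{lem: G}
The varieties $G$, $Z(s)$ and $Z(s')$ are irreducible. A point $R$ lying on none of these divisors is transverse to every rational subspace of dimension $n-r$.
\end{lemma}

\begin{proof}
Let $R$ be such a geometric point. The spaces $R\cap\sigma^{-1}R\cap\dots\cap\sigma^{-j}R$ drop in dimension by exactly one at each step until they vanish, since otherwise $R$ would contain a rational vector. It follows that $R$ has a basis $\omega,\omega^\sigma,\dots,\omega^{\sigma^{r-1}}$, and $\omega$ lies in no rational hyperplane. Transversality is now the nonvanishing of a Moore determinant.

Such vectors $\omega$ form an irreducible variety, so $G$ is irreducible. This argument works for all $0<r<n$. It therefore applies to $Z(s)$ and $Z(s')$, which are the analogues of $G$ for $\bS_1/ks$ and $\ker s'$.
\end{proof}

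Let $P$ classify tuples $(R,R^-,R^+,\beta)$, where
\begin{itemize}
\item $R\in G$, and $R^-\subset R\cap R^\sigma$ and $R^+\supset R+R^\sigma$ have dimensions $r-2$ and $r+2$;
\item $\beta$ is a nondegenerate symmetric form on $R^+/R^-$ for which $R/R^-$ and $R^\sigma/R^-$ are isotropic.
\end{itemize}
The map $P\to G$ is smooth with geometrically irreducible fibers. Define $P\times\PP^1\to\cD$ by
\[
B_0=R\oplus R^\perp,\qquad B_1(e_1:e_2)=\{(u,u')\in R^+\oplus(R^-)^\perp:\ e_2\,\beta(u,-)=e_1\,u'|_{R^+}\}.
\]

\begin{prop}\label{prop: test}
This map lifts to $\wt\cD$. Fix a lift, and let $s_1,s_2\in\bS_1$ be nonzero rational vectors. Then there is $z\in\CH^2(\wt\cD)$ whose pullback to $P\times\PP^1$ has pushforward $Z(s_1)-Z(s_2)$ in $\CH^1(P)$.
\end{prop}

\begin{proof}
Choose a rational decomposition $\bS_1=C\oplus A_1$ with $\dim C=r$, and put $A=A_1\oplus A_1^\perp$. Over the chart $\cD_A$, the space $R$ is the graph of some $m\in\Hom(C,A_1)$, and $m^\sigma-m=u\otimes\lambda$ has rank one. Take $v=(v_1,v_2)$, with $v_1\in C$ and $v_2\in A_1^\vee$ rational and nonzero. Then
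\[
b=(v_1+mv_1,\ v_2-m^tv_2),\qquad \zeta=-2v_2(mv_1),\qquad \zeta^q-\zeta=-2\lambda(v_1)v_2(u).
\]
The map $m\mapsto m^\sigma-m$ is \'etale. So $\operatorname{div}(\zeta)=H^++H^-$ is reduced, where $\lambda(v_1)=0$ on $H^+$ and $v_2(u)=0$ on $H^-$. The locus $b=b^\sigma$ has codimension two and may be ignored. On the chart, $H^+$ is the sum of the $Z(s)$ over rational $s\in v_1+A_1$ with $v_2(s)=0$.

\emph{The lift.} Map $B_0$ to $\cT$ by $b_0\mapsto(b_0,0,-b_2)$, where $b_2\in B_2$ is congruent to $b_0$ modulo $A$. The kernel is $B_0\cap B_1\cap B_2$. Let $I$, $\Pi^+$ and $\Pi^-$ be the images of
\[
B_0\cap B_2,\qquad (R\cap R^\sigma)\oplus R^\perp,\qquad R\oplus(R+R^\sigma)^\perp.
\]
Modulo $R^-\oplus(R^+)^\perp$, the space $B_0\cap B_2$ is a plane in which $B_1(e_1:e_2)$ cuts out the tautological line. Thus $I$ is a line bundle of degree one on each $\PP^1$. The $\Pi^\pm$ are planes meeting in $I$. They are isotropic, as one sees by evaluating $\langle b_0,b_2\rangle$, so they lie in opposite families. Declaring $\Pi^+$ positive defines a lift over the chart. It extends to $P\times\PP^1$ by normality. Using the other lift only changes signs below.

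\emph{The pushforward.} Generically on $H^\pm$, the section $\mathsf s$ lies in $\Pi^\pm$ and not in $I$. Hence $\cM\cong I^{\pm1}$ there. Over the chart, $z_{A,v}$ therefore has pushforward
\[
H^+-H^-\sim2H^+.
\]
On all of $P$, this holds up to divisors outside the chart. By Lemma \ref{lem: G}, those are the $Z(s)$ with $s\in A_1$ and the $Z(s')$ with $s'\in A_1^\perp$.

The group $\Hom(C,A_1)(k)\subset\GL(\bS_1)(k)$ fixes each of these divisors. It acts on the orientation cover of the chart, hence on the components of $\wt\cD$ that meet it, and our lift is equivariant. Subtracting a translate from $z_{A,v}$ therefore removes the ambiguity. We obtain a class with pushforward exactly
\[
2\sum_{s\in v_1+A_1,\ v_2(s)=0}Z(s)\ -\ 2\sum_{s\in v_1+A_1,\ v_2(s)=1}Z(s).
\]
As the choices vary, these expressions span a nonzero $\GL(\bS_1)(k)$-stable space of formal combinations of degree zero of points of $\PP(\bS_1)(k)$. The representation on all such combinations is irreducible, by double transitivity. The proposition follows.
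\end{proof}

\section{Theta classes}\label{sec: theta}

We now map a product of moduli spaces to $\cD$, and use the cycles of \S\ref{sec: DL} to prove the converse of Proposition \ref{prop: cuspidal}.

\subsection{The existence theorem}

\begin{thm}\label{thm: existence}
Let $E/F$ be non-isotrivial. Every $f\in\pi_E$ is of the form $f_\theta$, for a class $\theta\in D_E(S)$ at some level with $\Phi^*\theta=q\theta$.
\end{thm}

\subsubsection{Reduction to a periodic class}
Call $\theta$ \emph{periodic} if it is fixed by a positive power of $q^{-1}\Phi^*$. It suffices to find one periodic $\theta$ with $f_\theta\neq0$. Indeed, it then has an eigencomponent with nonzero associated function and eigenvalue $q\epsilon$, where $\epsilon$ is a root of unity. Since $\Phi$ raises $\deg\cF_0$ by one, we can shrink $\Xi$ and multiply by $\epsilon^{-\deg\cF_0}$ to make the eigenvalue $q$. The theorem then follows from Proposition \ref{prop: cuspidal} and the irreducibility of $\pi_E$.

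\subsubsection{Reduction to split multiplicative reduction}
Let $\chi$ be a quadratic character of conductor dividing $N$. On $S$ we have $\det\cF_0^\sigma=\det\cF_0(x-y)$. By geometric class field theory, the double covers $x^*\chi$ and $y^*\chi$ of $S$ are isomorphic. So $E^\chi_x\times E^\chi_y$ is a twist of $E_x\times E_y$ by $(-1,-1)$, and $D_{E^\chi}(S)\cong D_E(S)$. This isomorphism respects $\Phi^*$ and $f_\theta$ up to locally constant signs, so it preserves periodicity and nonvanishing.

The $j$-invariant of $E$ has a pole. After twisting, we may therefore assume that $E$ has split multiplicative reduction at a place $\infty$.

\subsection{Moduli spaces}
\subsubsection{Drinfeld modular curves}
An elliptic sheaf $V$ of rank two and characteristic $x$ \cite{Dr2} is a chain of bundles $V_i\subset V_{i+1}$ on $X$, with quotients of length one above $\infty$ and with $V_{i+2\deg\infty}=V_i(\infty)$. It is equipped with compatible inclusions $V_{i-1}^\sigma\subset V_i$ of colength one at $x$. Its \emph{pole} is the support of $V_1/V_0$. Write $V[j]$ for the shifted chain, and put $\Phi V=V[-1]^\sigma\subset V$.

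For a nonzero effective divisor $Z$ prime to $\infty$, let $M_Z$ be the moduli curve over $F$ of elliptic sheaves with level $Z$ structure and $\chi(V_0)=0$. We recall the following from \cite{Dr1,GR,Ge}.
\begin{enumerate}
\item[(D1)] The curve $M_Z$ is smooth and irreducible, and $\SL_2(\cO_Z)$ preserves each of its geometric components.
\item[(D2)] The line bundle $V_i/(\Phi V)_i$ on $M_Z$ is torsion. The chain $\det V$ is pulled back from the moduli space in rank one, which is $\Spec F'$ for a finite separable extension $F'/F$.
\item[(D3)] If $Z$ contains the conductor of $E$ away from $\infty$, there is a finite $F$-morphism from the compactification $\ol M_Z$ to $E$ which takes the cusps to torsion points.
\end{enumerate}

\subsubsection{The symplectic bundles}
Let $\omega$ be the canonical bundle of $X$. Fix a bound on the instability of $\cF_0$ that defines fiberwise dense opens $S^\circ\subset S$ and $S'^\circ\subset S'$, and that is satisfied by $\cO\oplus\omega$. The divisor $Z$ will be large in terms of this bound and of $E$. Take $N=2Z+\infty$, and let $\Xi$ be generated by a uniformizer at $\infty$. Put $M=M_{2Z}$, and map it to $E$ through $M_Z$. Fix a trivialization of $\omega$ on $N$.

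For $(\cF,V,V')\in S^\circ\times_{\eta^2}(M\times M)$, let $j$ be the integer for which
\[
\cN=\det\cF_0\otimes\det V_j\otimes(\det V_0')^{-1}
\]
has the same degree as $\omega$. If $V[j]$ and $V'$ have the same pole, then $\cN\cong\cN^\sigma$ compatibly with the level structure on $2Z$. The isomorphism class of $\cN$ with its level structure is then locally constant. Let $T$ be the open and closed locus where the poles agree and this class is that of $\omega$. On $T$ the isomorphism $\cN\cong\omega$ is unique.

Consider the sheaves of homomorphisms of chains
\[
\cQ_0=\mathcal Hom(V',V[j]),\qquad \cQ_1=\mathcal Hom(V',\Phi V[j]),\qquad \cQ_2=\mathcal Hom(\Phi V',\Phi V[j])=\cQ_0^\sigma.
\]
These are bundles of rank four. The determinant is a quadratic form on them, and it is perfect away from $\infty$. At $\infty$ they are locally Eichler orders. Let $\cQ_i^\sharp\supset\cQ_i$ be the dual lattice. Let $\cF_i^-\subset\cF_i$ consist of the sections whose value at $\infty$ is a multiple of the second basis vector. Then
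\[
\cW_i=\cF_i\otimes\cQ_i+\cF_i^-\otimes\cQ_i^\sharp
\]
is a bundle of rank eight with a perfect $\omega$-valued symplectic form. It is unchanged by $\Xi$, and $\cW_2=\cW_0^\sigma$.

Consecutive $\cW_i$ have intersection of colength two. Explicitly,
\begin{equation}\label{eq: quotient}
\cW_0/(\cW_0\cap\cW_1)=\bigl(\cF_0/\cF_1(-x)\bigr)\otimes\bigl(V_j/(\Phi V)_j\bigr)\otimes(V_0'|_x)^\vee.
\end{equation}
Away from the curves $C_g$, the intersection $\cW_0\cap\cW_2$ has colength four. This is clear if $x\neq y$. If $x=y$, it follows by tensoring the relative positions $(1,-1)$ of $\cF_0,\cF_2$ and $(1,0,0,-1)$ of $\cQ_0,\cQ_2$.

\subsubsection{The map to $\cD$}
The level structures identify $H^0(\cW_i(Z)/\cW_i(-Z))$, with its residue pairing, with a fixed symplectic space $\bS$ over $k$. The $\cW_i$ and their sums and intersections form a bounded family independent of $Z$. For large $Z$ we thus have $H^0=0$ after twisting by $-Z$, and $H^1=0$ after twisting by $Z$. The subspaces $B_i=H^0(\cW_i(Z))$ are then Lagrangian, and the codimensions of their intersections are the colengths above. We obtain
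\[
\kappa\colon T\to\cD,
\]
which takes values in $\cD^\flat$ away from the $C_g$.

Define $\kappa'\colon T'\to\cD$ similarly over $S'^\circ$, using $\cF_1'$ and $\mathcal Hom(\Phi V',V[j])$ as the middle terms. The map $\Phi(\cF,V,V')=(\Phi\cF,V^\sigma,V')$ lowers $j$ by one and rotates the $\cW_i$. Hence $\kappa'\Phi=\rho\kappa$ over the fiberwise dense open $S^\circ\cap\Phi^{-1}(S'^\circ)$.

\subsection{Periodicity}
Put $\wt T=T\times_\cD\wt\cD$. Let $u$ be a locally constant function on $\wt T$, and let $z\in\CH^2(\wt\cD)$. Push $u\cdot\kappa^*z$ forward to $S^\circ\times_{\eta^2}(M\times M)$, extend it over the cusps, push it forward to $S^\circ\times_{\eta^2}(E\times E)$, and project to the minus part. By (D3) and \S\ref{ssec: chow}, the result
\[
\Theta(u,z)\in D_E(S)
\]
does not depend on the extension.

\begin{lemma}\label{lem: periodic}
The class $\Theta(u,z)$ is periodic.
\end{lemma}

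\begin{proof}
Define $\Theta'$ in the same way using $T'$. Away from the flopping curves, $T=T'$ and their maps to $\cD_4$ agree. By (O3) this identifies $\wt T$ with $\wt T'$ there, and so identifies their locally constant functions. We claim that $\Theta=\Theta'$.

By (O3), over $\cD^\flat$ we can write
\[
z=z_4+\delta\,c_1+\lambda\,c_2.
\]
Here $z_4$ comes from $\wt\cD_4$, the class $\delta$ is a divisor, $\lambda$ is locally constant, and $c_1,c_2$ pull back to the Chern classes of \eqref{eq: quotient}. It suffices to show that the last two terms contribute zero. The argument for $\Theta'$ is symmetric.

By (D2), $c_1$ is pulled back from $S^\sharp=S^\circ\times_{\eta^2}\Spec(F\otimes F')$. The second term then contributes zero by the projection formula, since $\CH^1(S^\sharp\times_{\eta^2}(E\times E))^-=0$. Also by (D2), $c_2$ is pulled back from the product of $S^\circ$ with the second copy of $M$. The third term therefore pushes forward to a class that is invariant under the inversion of $E_x$. This proves the claim.

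By (O2), $\Phi$ lifts to $\wt\Phi\colon\wt T\to\wt T'$ over a fiberwise dense open of $S$. This map and $\Phi\times\Frob_E\times\mathrm{id}$ are radicial of the same degree, so pullback by them commutes with the pushforwards above. Hence
\[
\Phi^*\Theta(u,z)=\Phi^*\Theta'(u,z)=\Theta(\wt\Phi^*u,\wt\rho^{\,*}z).
\]
Finally, $\wt\Phi$ permutes the finitely many components of $\wt T$, and $q^{-1}\wt\rho^{\,*}$ has order dividing four.
\end{proof}

\subsection{Splitting the orientation cover}

\begin{lemma}\label{lem: split}
If $Z$ is sufficiently large, then $\wt T\to T$ has a section.
\end{lemma}

\begin{proof}
Since $T$ is regular, by (O1) it suffices to show that $w=0$ over the function field $K$ of each component. We compute \eqref{eq: witt} using the rational Lagrangian $A=H^0(\cW_0/\cW_0(-Z))$.

A fixed twist of $\cF_0$ is globally generated. A general section $\sum c_is_i$ of it defines a line $L$ in the generic fiber of $\cF_0$. The lines $L$ and $L^\sigma$ are transverse along $Z$, because the monomials $c_ic_j^q$ are distinct and $K$ is infinite. The degrees of the associated line subbundles are bounded independently of $Z$.

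Let $\cL=L\otimes\cQ_0$, a Lagrangian in the common generic fiber of the $\cW_i$. Its jets along $Z$ form a Lagrangian $\cL_Z\subset\bS\otimes K$.

We first show that $\tau(\cL_Z,B_i,B_{i+1})=0$. Two lattices and a line in a plane over a local field have a common adapted basis. Hence
\[
\cL\cap(\cW_i+\cW_{i+1})=\cL\cap\cW_i+\cL\cap\cW_{i+1}.
\]
For large $Z$, an element of $B_i+B_{i+1}$ whose jet lies in $\cL_Z$ is a section of $\cL$. By vanishing of $H^1$, it is then a sum of elements of $\cL_Z\cap B_i$ and $\cL_Z\cap B_{i+1}$. The index vanishes by \S\ref{ssec: maslov}.

The cocycle relation and Frobenius invariance now give
\begin{align*}
w&=\tau(\cL_Z,A,B_0)-\tau(\cL_Z,A,B_2)\\
&=\tau(\cL_Z^\sigma,A,B_2)-\tau(\cL_Z,A,B_2)=\pm\tau(A,\cL_Z,\cL_Z^\sigma)\pm\tau(B_2,\cL_Z,\cL_Z^\sigma).
\end{align*}
The first term on the right vanishes, since transversality gives $A=A\cap\cL_Z+A\cap\cL^\sigma_Z$.

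For the second term, write $b\in B_2$ generically as $b'+b''$, with $b'\in\cL$ and $b''\in\cL^\sigma$. The term is the class of the form $\Res_Z\langle b',b''\rangle$ on $B_2$. Let $D$ be the sum of $\infty$ and the divisor where $L$ and $L^\sigma$ meet in $\cF_2$. It is disjoint from $Z$ and has bounded degree. By the residue theorem, our form equals $-\Res_D\langle b',b''\rangle$. It is pulled back along $B_2\to H^0(\cW_2|_{2D})$, which is surjective for large $Z$.

Over the completion along $D$, split the chain $\Phi V[j]$ into two chains of rank one. This splits $\cQ_2$ and $\cQ_2^\sharp$ compatibly into two summands on which the determinant vanishes. The residue form vanishes on each of the corresponding summands of $H^0(\cW_2|_{2D})$. Its Witt class is therefore zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm: existence}}
Let $u$ be the characteristic function of a section of $\wt T\to T$. Let $g$ be the bundle $\cO\oplus\omega$ with its standard level structure. By Lemma \ref{lem: periodic}, it suffices to find $z$ with $\Theta(u,z)\cdot C_g\neq0$.

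The preimage of $C_g$ in $T$ is $C_g\times_FJ$, where $J\subset M\times_FM$ is open and closed and contains the diagonal. On $J$ we have $j=0$, and the determinant on $\cQ_0$ takes values in $\cO$. The decomposition $\cW_0=\cQ_0\oplus(\cQ_0^\sharp\otimes\omega)$ gives $\bS=\bS_1\oplus\bS_1^\vee$, where $\bS_1$ is the space of $2\times2$ matrices with entries in $\cO(Z)/\cO(-Z)$. Set
\[
R=H^0(\cQ_0(Z)),\qquad R^-=H^0(\cQ_1(Z)),\qquad R^+=H^0(\cQ_1(Z+x)).
\]
Choose a uniformizer at $x$, and let $\beta$ be the form induced by the determinant. Then $R^+/R^-$ is a space of $2\times2$ matrices. Its subspace $R/R^-$ consists of the matrices with image in a given line, and $R^\sigma/R^-$ of those killing a given line. These are isotropic planes meeting in a line, so we obtain a map $J\to P$.

Along $C_g$, the bundle $\cF_1$ is the upper modification of $\cF_0$ in a variable direction $e$. The quotient $\cW_1/(\cW_1\cap(\cF_0\otimes\cQ_1))$ at $x$ is $e\otimes R^+/R^-$. Thus, for a suitable coordinate on $C_g$, the restriction of $\kappa$ is induced by the test family $P\times\PP^1\to\cD$. On each component of $C_g\times_FJ$, the two lifts to $\wt\cD$ agree up to the deck transformation.

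Let $s_1\in\bS_1$ be the identity matrix. Let $s_2$ be a matrix over $\cO_Z$ whose determinant is not constant. Take $z$ as in Proposition \ref{prop: test}. The classes of \S\ref{ssec: cycles} can be chosen anti-invariant under the deck transformation, so we may assume that $z$ is too. Integrating $u\cdot\kappa^*z$ over $C_g$ then gives, on each component of $J$, the pullback of $\pm(Z(s_1)-Z(s_2))$.

Suppose that $s_i\in R$ at a geometric point of $J$. Then $s_i$ is the jet of some $\phi\in H^0(\cQ_0)$, whose determinant is constant. This is impossible for $s_2$. For $s_1$ we get $\det\phi=1$. Moreover $\phi=\phi^\sigma$, since the two have the same jet. So $\phi$ is an isomorphism of elliptic sheaves respecting the level $Z$ structures, and the level $2Z$ structures differ by an element of $\SL_2(\cO_{2Z})$.

The pullback of $Z(s_1)$ is therefore an effective divisor, supported on $M\times_{M_Z}M$ and containing the diagonal. By (D1) it lies in a single component of $J$. Its pushforward to $E\times_FE$ is a positive multiple of the diagonal. Hence $\Theta(u,z)\cdot C_g\neq0$. \qed

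\section{Vanishing of Chow groups}\label{sec: vanishing}

We now let the relation of Theorem \ref{thm: flop} act on cycles. Since it holds over an open subset of $X$, we first have to give the cycles compact support.

\subsection{Cycles with compact support}
Spread $Y$ out to a product of elliptic schemes $Y_U$ over a dense affine open $U\subset X$. Write $\mathsf M_\ell$ for the local system $H^1(E_1)\otimes H^1(E_2)\otimes H^1(E_3)$ on $U$. Write $H^*_{\mathrm{mot},c}$ for motivic cohomology with compact support.

\begin{lemma}\label{lem: boundary}
For $U$ sufficiently small, the map $H^4_{\mathrm{mot},c}(Y_U,\Lambda(2))^-\to\CH^2(Y_U)^-$ is an isomorphism.
\end{lemma}

\begin{proof}
In Voevodsky's category over $k$ with rational coefficients, consider the boundary triangle \cite{Wi}
\[
\partial M(Y_U)\to M(Y_U)\to M^c(Y_U).
\]
Frobenius and the three inversions act on it. Let $\partial$ be the minus part of $\partial M(Y_U)$. It suffices to show that $\Hom(\partial,\Q(2)[j])=0$ for all $j$.

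The motive $\partial$ is of abelian type. Indeed, after shrinking $U$ and passing to a finite \'etale cover, the $E_i$ have strictly semistable models. The fiber product of these models has a toroidal resolution with normal crossings boundary. Its boundary strata are torus torsors over products of smooth curves and points. The boundary motive is built from the motives of these strata, and $\partial$ is a summand of it.

For every $\ell\nmid q$, the realization of $\partial$ is assembled from the groups $H^*(I_v,\mathsf M_\ell)$ for $v\notin U$. By \cite[1.8.1]{De} and duality, $H^0$ has weights $\le3$ and $H^1$ has weights $\ge5$. Thus $\Frob-q^2$ is invertible on all these realizations. By Ancona's theorem \cite{An}, a morphism of mixed motives of abelian type over a finite field is invertible if all its $\ell$-adic realizations are. So $\Frob-q^2$ is invertible on $\partial$.

On the other hand, Frobenius acts by $q^2$ on the weight two motivic cohomology of any smooth $k$-variety \cite{GL}. By alterations, localization and induction on dimension, $\Frob-q^2$ acts nilpotently on weight two cohomology with compact support. It is therefore both nilpotent and invertible on $\Hom(\partial,\Q(2)[j])$.
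\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}
Choose $f_i\in\pi_{E_i}$ with $\cP(f_1,f_2,f_3)\ne0$. By Theorem \ref{thm: existence} we have $f_i=f_{\theta_i}$ with $\Phi^*\theta_i=q\theta_i$, and we may take the $\theta_i$ at a common level. Apply Theorem \ref{thm: flop}, rescale, and spread out. For all sufficiently small $U$ we obtain $K,K'\in\CH^4(Y_U\times Y_U)^-$ with
\[
\Phi_*K=q^2K',\qquad K-K'=\Delta_Y^-.
\]

Any class in $\CH^2(Y)^-$ extends to $\CH^2(Y_U)^-$. By Lemma \ref{lem: boundary} it lifts uniquely to a class $\xi$ with compact support, and $\Frob^*\xi=q^2\xi$. Since $\xi$ has compact support, the class $K(\xi)=\pr_{2*}(K\cdot\pr_1^*\xi)\in\CH^2(Y_U)$ is defined. By the projection formula,
\[
q^2K'(\xi)=(\Phi_*K)(\xi)=K(\Frob^*\xi)=q^2K(\xi).
\]
Hence $\Delta_Y^-(\xi)=0$. This is the class we started with, so $\CH^2(\mathsf M)=0$.

The same calculation applies in $\ell$-adic cohomology. It shows that the map $H^1_c(U_{\bar k},\mathsf M_\ell)\to H^1(U_{\bar k},\mathsf M_\ell)$ kills every Frobenius eigenvector with eigenvalue $q^2$. The kernel of this map has weights $\le3$, so there is no such eigenvector. Therefore $L(\mathsf M,2)\neq0$. \qed

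\begin{proof}[Proof of Corollary \ref{cor: griffiths}]
Decompose each $h(E_i)$ as $h^0\oplus h^1\oplus h^2$. Apart from $\CH^2(\mathsf M)$, the resulting summands of $\CH^2(Y)\otimes\Q$ are of two kinds. The coordinate axes and the groups $\Hom(E_i,E_j)\otimes\Q$ inject into cohomology. The groups $E_i(F)\otimes\Q$ and the Albanese kernels of the $E_i\times_FE_j$ are algebraically trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm: four}}
View the newform $f$ of a curve $E=E_i$ as a function on rank two bundles on $\PP^1$, up to twist, with a line in the fiber at each point of $\Sigma$. The Atkin--Lehner involution at $s$ changes the parity of the degree and acts on $f$ by $-a_s(E)$. By hypothesis it fixes $f_1f_2f_3$. It therefore suffices to sum over bundles of odd degree.

Cuspidality says that $f$ sums to zero over each space of parabolic extensions of two line bundles. So $f$ vanishes when such a space is zero. In odd degree this leaves only the bundle $\cO(1)\oplus\cO$, with at most one of the four lines contained in $\cO(1)$.

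Suppose first that no line is contained in $\cO(1)$. The extension space is dual to $H^0(\cO(1))$, so the nonsplit objects are indexed by $v\in\PP^1(k)$. Since $L(E,s)=1$, we have $\sum_{v\in\PP^1(k)}a_v(E)=0$. The Whittaker expansion then shows that, after scaling, $f$ takes the value $a_v(E)$ at the object indexed by $v$, and the value $0$ at the split object.

Suppose next that only the line at $s$ is contained in $\cO(1)$. There is one split object, with $q-1$ automorphisms modulo scalars, and one nonsplit object. The split object also lies in the one-dimensional space of extensions in the opposite order. The nonsplit member of that space is the object indexed by $v=s$ above. Applying cuspidality to both spaces, we find that $f$ equals $-(q-1)a_s(E)$ at the split object and $a_s(E)$ at the nonsplit one.

The nonsplit objects have only scalar automorphisms. The period is thus a nonzero multiple of
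\begin{equation}\label{eq: period}
\sum_{v\in\PP^1(k)-\Sigma}a_v(E_1)a_v(E_2)a_v(E_3)+4\bigl((q-1)^2-2\bigr).
\end{equation}
At each $s\in\Sigma$, the Frobenius eigenvalues on the inertia invariants of $\mathsf M_\ell$ are $-1,-q,-q$. The local system has no geometric invariants. Hence $H=H^1(\PP^1_{\bar k},j_*\mathsf M_\ell)$ has dimension $4\cdot5-2\cdot8=4$. By the trace formula, \eqref{eq: period} equals $4q^2-\Tr(\Frob\mid H)$. The four eigenvalues have absolute value $q^2$, so this vanishes only if they all equal $q^2$. Thus $L(\mathsf M,2)\neq0$ implies $\cP\neq0$, and Theorem \ref{thm: main} applies.

Finally, let $E_0$ be the displayed curve, with $q\equiv1\pmod{10}$. It has discriminant $t^5(t^2-11t-1)$, and $(0,0)$ is a point of order $5$. Its four bad places are rational and multiplicative. The fibers at $0$ and $\infty$ are split. So are the other two, because their tori have a rational point of order $5$ and $5\nmid q+1$.

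The constant twist $E$ therefore has $a_s(E)=-1$ for all $s\in\Sigma$. At a good rational point, $a_v(E)\equiv-(q+1)\equiv-2\pmod5$. So \eqref{eq: period} is congruent to $-8(q-3)-8\equiv3\pmod5$. The period is nonzero, and Theorem \ref{thm: main} gives $L(\mathsf M,2)\ne0$. \qed

\end{document}
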